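\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newcommand{\ol}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dif}{d}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\re}{Re}
\def\phi{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Embedding germs with positive normal bundle]{On the classification of the embedding germs\\ of compact Riemann surfaces\\ with positive normal bundle}
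\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\section*{Abstract}
\begin{quote}
{\footnotesize
We classify, by a convergent normal form, the germs of embeddings of a compact Riemann surface into complex manifolds, with positive normal bundle. The genus, the codimension and the degree are arbitrary. The normal form consists of unconstrained holomorphic data over the conjugate Riemann surface. It is unique up to finitely many parameters, and the embedding is recovered from it as a leaf space.

In genus zero, this classifies the germs of quaternionic manifolds, of anti-self-dual manifolds and, more generally, of the twistor spaces with positive normal bundle.}
\end{quote}

\section*{Introduction}

Much of Twistor Theory consists in replacing the points of a manifold with Riemann spheres, embedded with positive normal bundle into a complex manifold. In this way, a germ of an anti-self-dual manifold, of a quaternionic manifold of dimension $4n$, or of a three-dimensional Einstein--Weyl space becomes an embedding germ of the sphere, endowed with a conjugation, whose normal bundle is $2\ol(1)$, $2n\ol(1)$, or $\ol(2)$, respectively \cite{AHS}, \cite{Sal}, \cite{Hit}. Pantilie \cite{Pan1} studied these correspondences in the setting of co-CR quaternionic geometry and found the geometric counterpart of the germs with normal bundle $l\ol(k)$. He later treated all the nonnegative normal bundles \cite{Pan2}.

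Such correspondences link two problems, both singled out in \cite{Pan2}, without solving either: (1) the classification of the germs of geometric structures, and (2) the classification of the germs of embeddings of compact complex manifolds.

Problem (2) goes back to Grauert \cite{Gra} and Griffiths \cite{Gri}. Finitely many invariants suffice if the normal bundle is negative, or if it is sufficiently positive and the submanifold has dimension at least two (see also \cite{GonSto}). For a curve with positive normal bundle there are infinitely many invariants. To our knowledge, convergent normal forms have been obtained only for curves in surfaces: by Il'yashenko \cite{Ily} in genus one, and by Mishustin in genus zero \cite{Mis1} (see also \cite{HurKam}, \cite{FalLor}) and in genus $g\geq2$ when the self-intersection number is greater than $2g-2$ \cite{Mis2} (see \cite{Tho}). Formal isomorphisms between two positive germs are known to converge \cite{ComGra}, \cite{Hir}. This gives no normal form, as the latter is, a priori, only a formal neighbourhood.

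In this paper, we solve (2) for every compact Riemann surface $C$ and every positive (that is, ample) normal bundle $N$. Let $N_0$ be the sum of the stable constituents of $N$, let $\odot$ denote the symmetric product, and let $\Bc$ be the vector space of series $\psi=\sum_{k\geq1}\psi_k$ whose terms are harmonic representatives of classes in
$$H^1\bigl(C,TC\otimes\odot^kN_0^*\bigr)\oplus H^1\bigl(C,N_0\otimes\odot^{k+1}N_0^*\bigr)$$
and grow at most geometrically. We prove (Theorem \ref{thm:main}) the following:

\quad(i) Any $\psi\in\Bc$ defines an embedding germ $X_\psi$ of $C$ with normal bundle $N$.

\quad(ii) Any embedding germ of $C$ with normal bundle $N$ is isomorphic to some $X_\psi$, and the ways of achieving this depend on finitely many parameters.

If $g\geq1$ and $N$ is semistable then $\psi$ is unique, once the normal bundle is identified with $N$ (Corollary \ref{cor:semistable}). This includes all the curves of genus $g\geq1$ with positive self-intersection number in surfaces.

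The difficulty is the convergence of $\psi$, and our proof of it is twistorial, in any genus. We realise $X_\psi$ as a local leaf space of the vector field
$$\pa_z+\bigl(a(z,c)-\kappa\la^2\bigr)\pa_\la+\bigl(b(z,c)-\la Sc\bigr)\cdot\pa_c$$
on a bundle of Riemann spheres. Here $z$ is a coordinate on the conjugate of $C$, the functions $a$ and $b$ are the components of $\psi$, and $\kappa$ and $S$ are curvatures. We deform this bundle by means of the given germ, straighten it again by a theorem of Kodaira, and read off the normal form from the resulting vector field.

Looking for invariants on the conjugate curve is the idea of Bers \cite{Ber} and of Ahlfors and Weill \cite{AhlWei} in Teichm\"uller theory. Spheres with trivial normal bundle are used to obtain convergence in Mishustin's work (see \cite{FalLor}), and we transport an error term by a contracting flow as Sternberg does in \cite{Ste}. The formal part of the argument is standard deformation theory.

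Finally, we apply the classification to problem (1). We obtain the germs of all the twistor spaces with positive normal bundle (Corollary \ref{cor:real}), and thus of all the quaternionic and anti-self-dual manifolds (Corollary \ref{cor:quat}), in terms of free convergent series.

\section{Positive vector bundles and deformation data}

In this section we fix the notation and define the normal forms.

Throughout, $C$ is a compact connected Riemann surface of genus $g$, and $N$ is a holomorphic vector bundle over $C$, of rank $r\geq1$. We assume that $N$ is \emph{positive}: each nonzero quotient bundle has positive degree. Equivalently, $N$ is ample \cite{Har}.

An \emph{embedding germ} is the germ along $C$ of a complex manifold $X\supseteq C$. It is \emph{marked} if an isomorphism between $N$ and its normal bundle is given. Isomorphisms of marked germs are required to be the identity on $C$ and to preserve the markings.

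Let $\kappa=1,0,-1$ according as $g=0$, $g=1$, $g\geq2$, and set
$$\Psi(x,z)=\kappa^{-1}\log(1+\kappa xz)\quad(\kappa\neq0),\qquad\Psi(x,z)=xz\quad(\kappa=0).$$
We fix a conformal metric on $C$ which is locally of the form $\varrho\,|\!\dif\!x|^2$, where $\varrho=\Psi_{xz}(x,\bar x)=(1+\kappa|x|^2)^{-2}$. We also denote $\la_0=\Psi_z(x,\bar x)=x/(1+\kappa|x|^2)$. Thus
\begin{equation}\label{e:lambda0}
\pa_x\la_0=\varrho,\qquad\pa_{\bar x}\la_0=-\kappa\la_0^2.
\end{equation}

The Harder--Narasimhan filtration of $N$ can be refined to one whose quotients $N_i$ are stable. Their degrees are positive. Each $N_i$ has a Hermitian metric with constant central curvature (\cite{NarSes}, in the form given in \cite{Don}). Hence $N_0=\bigoplus N_i$ has curvature $S\varrho\dif\!x\wedge\dif\!\bar x$, where $S=\bigoplus s_i\,{\rm Id}_{N_i}$ and the $s_i$ are positive constants, proportional to the slopes. Let $s=\min s_i$.

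We may identify $N$ with $N_0$ endowed with the operator $\bar\pa-b_0$, where $b_0$ is a strictly upper triangular $(0,1)$-form. By Hodge theory, applied to one diagonal after another, we may assume $b_0$ harmonic. After conjugating by a constant diagonal automorphism, we may also assume $|b_0|\leq s/8$. If $N$ is a sum of stable bundles (for example, if $g=0$) we take $N=N_0$ and $b_0=0$. These choices are fixed from now on.

A \emph{standard chart} consists of a coordinate $x$ as above and of holomorphic fibre coordinates $y$ on $N_0$, adapted to its decomposition, in which the metric is $\langle e^{-\Psi(x,\bar x)S}y,y\rangle$. Any point of $C$ is the centre $x=0$ of a standard chart. Two standard charts are related by
\begin{equation}\label{e:charts}
\tilde x=\theta(x),\quad\tilde y=Ue^{\chi(x)S}y,\quad\text{where}\quad\Psi\bigl(\theta(x),\bar\theta(z)\bigr)=\Psi(x,z)+\chi(x)+\bar\chi(z).
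\end{equation}
Here $\chi$ is holomorphic, $\bar\chi(z)=\overline{\chi(\bar z)}$, and $U$ is a constant unitary matrix commuting with $S$. Indeed, $\theta$ is an isometry, and a holomorphic function with unitary values is constant.

We shall use the fibre coordinates $c=e^{-\Psi(x,\bar x)S}y$, which change by $\tilde c=Ue^{-\bar\chi(\bar x)S}c$. Partial derivatives refer to the coordinates $(x,c)$, and $|c|$ denotes the Hermitian norm of $N_0$.

Let $\Ac$ be the sheaf of smooth functions on $N_0$ which are holomorphic on the fibres. As a derivation of $\Ac$, the field $\pa_x$ is the $(1,0)$-part of the Chern connection. We say that a derivation $f\pa_x+h\cdot\pa_c$, with coefficients in $\Ac$, has \emph{weight at least $k$} if $f=O(|c|^k)$ and $h=O(|c|^{k+1})$. Its term of weight $k$ is a smooth section of
$$\Gc_k=\bigl(TC\otimes\odot^kN_0^*\bigr)\oplus\bigl(N_0\otimes\odot^{k+1}N_0^*\bigr).$$
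Let $\Hc_k\cong H^1(C,\Gc_k)$ be the space of harmonic $(0,1)$-forms with values in $\Gc_k$.

The eigenvalues of the curvature of $\Gc_k$ are at most $2\kappa-ks$ on the first summand and at most $\max s_i-(k+1)s$ on the second. Hence there is a least $k_0\geq0$ such that $H^0(C,\Gc_k)=0$ for all $k>k_0$, and
$$\Pc=\bigoplus_{k\geq1}H^0(C,\Gc_k)$$
is finite dimensional. If $g\geq1$ and $N$ is semistable then all the $s_i$ are equal, so that $\Pc=0$.

\begin{defn}\label{d:datum}
A \emph{deformation datum} is the germ along $C$ of a form
$$\phi=\bigl(\varrho^{-1}a\,\pa_x+b\cdot\pa_c\bigr)\dif\!\bar x$$
with coefficients in $\Ac$, such that $a=O(|c|)$ and $b=b_0c+O(|c|^2)$. We write $\phi=(a,b)$, and denote by $\phi_k$ its term of weight $k\geq1$.

A \emph{normal form} is a deformation datum for which $\pa_xa=0$ and $\pa_xb=0$.
\end{defn}

A $(0,1)$-form on $C$ is harmonic if and only if it is annihilated by the $(1,0)$-part of the Chern connection. Thus $\phi$ is a normal form if and only if $\phi_k\in\Hc_k$ for all $k$. We therefore identify the set of normal forms with the vector space
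$$\Bc=\Bigl\{\,\sum_{k\geq1}\psi_k\;\Big|\;\psi_k\in\Hc_k\,,\ \sup_k\|\psi_k\|^{1/k}<\infty\Bigr\},$$
where $\|\cdot\|$ is the supremum over the unit ball bundle of $N_0$.

To any deformation datum we associate the vector field
$$L_\phi=\pa_{\bar x}+\varrho^{-1}a\,\pa_x+(b-\la_0Sc)\cdot\pa_c\,.$$
Here $\pa_{\bar x}-\la_0Sc\cdot\pa_c$ acts on $\Ac$ as the $\bar x$-derivative with $y$ fixed. Near $C$, the fields $L_\phi$ and $\pa_{\bar c_j}$ span the $(0,1)$-distribution of an almost complex structure $J_\phi$, which does not depend on the chart. It is integrable because the coefficients of $L_\phi$ are holomorphic in $c$. We denote by $X_\phi$ the resulting embedding germ. Its normal bundle is $(N_0,\bar\pa-b_0)=N$, so $X_\phi$ is marked.

\section{On the twistor space of a normal form}

Let $\overline C$ be the conjugate of $C$, with local coordinates $z=\bar x$. Consider, for a moment, $x$ and $z$ as independent variables, and set
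$$\la=\Psi_z(x,z)=\frac{x}{1+\kappa xz}\,,\qquad c=e^{-\Psi(x,z)S}y.$$
By \eqref{e:charts}, a change of standard chart gives
\begin{equation}\label{e:mirror}
\tilde z=\bar\theta(z),\qquad\tilde\la\dif\!\tilde z=\bigl(\la+\bar\chi'(z)\bigr)\dif\!z,\qquad\tilde c=Ue^{-\bar\chi(z)S}c.
\end{equation}

Thus the coordinates $(z,c)$ make the smooth manifold $N_0$ into a holomorphic vector bundle $W$ over $\overline C$. The coefficients $a$, $b$ of a normal form are holomorphic functions of $(z,c)$.

Further, the coordinates $(z,\la,c)$, with $\la\in\C P^1$, define a holomorphic bundle of Riemann spheres $Z\to W$. It has the holomorphic section $W_\infty=\{\la=\infty\}$, near which we use $\mu=1/\la$. It also has the smooth section $\iota:N_0\to Z$ given by $\la=\la_0$. The expression $\zeta=(\la-\la_0)\dif\!z$ does not depend on the chart, and $|\zeta|^2=|\la-\la_0|^2/\varrho$. We denote $Z_0=\{c=0\}$.

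In the coordinates $(z,\la,c)$, the derivative with respect to $z$, with $x$ and $y$ fixed, is $\pa_z-\kappa\la^2\pa_\la-\la Sc\cdot\pa_c$. Its product with $\dif\!z$ does not depend on the chart. This is clear for $\la$ near $\la_0$, and follows for all $\la$ as the expressions involved are polynomial in $\la$. For a normal form $\psi=(a,b)$, the forms $a\dif\!z^2$ and $b\dif\!z$ are globally defined. Hence, on setting
\begin{equation}\label{e:xi}
\xi_\psi=\pa_z+\bigl(a(z,c)-\kappa\la^2\bigr)\pa_\la+\bigl(b(z,c)-\la Sc\bigr)\cdot\pa_c\,,
\end{equation}
we obtain that $\xi_\psi\dif\!z$ is globally defined near $Z_0$, outside $W_\infty$. In particular, $\xi_\psi$ generates a holomorphic foliation by curves.

\begin{prop}\label{p:leaf}
Let $\psi$ be a normal form.

\quad{\rm (i)} If $h$ is a holomorphic map, defined near a point of $\iota(C)$, and $\xi_\psi h=0$, then $h\circ\iota$ is holomorphic on $X_\psi$.

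\quad{\rm (ii)} There exist a neighbourhood $\Uc$ of $\iota(C)$ and a holomorphic submersion $p_0:\Uc\to X_\psi$ such that $\xi_\psi p_0=0$ and $p_0\circ\iota={\rm Id}$ near $C$.
\end{prop}
\begin{proof}
By \eqref{e:lambda0} we have $L_\psi\la_0=a-\kappa\la_0^2$. Hence $L_\psi(h\circ\iota)=(\xi_\psi h)\circ\iota$ for any holomorphic $h$. As $h\circ\iota$ is holomorphic in $c$, this gives (i).

Along $\iota(N_0)$, the derivative of $\la-\la_0$ in the real direction $w\xi_\psi+\bar w\bar\xi_\psi$, where $w\in\C$, is $wa-\bar w\varrho$. As $a$ vanishes on $C$, the leaves are transversal to $\iota(N_0)$ near $\iota(C)$. Let $p_0$ be the projection of a tubular neighbourhood whose fibres are contained in the leaves.

If $h_0,\dots,h_r$ are independent local first integrals of $\xi_\psi$ then, by (i) and transversality, the $h_i\circ\iota$ are holomorphic coordinates on $X_\psi$. Since $h_i=(h_i\circ\iota)\circ p_0$, the map $p_0$ is holomorphic near $\iota(C)$.
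\end{proof}

\section{On the convergence of the normal forms}

The following result allows us to pass from a normalisation of finite order to an exact one.

\begin{thm}\label{thm:conv}
For any positive integer $j$ and any $\phi_1\in\Hc_1$ there exists an integer $K$ with the following property. Let $\phi$ be a deformation datum, with first term $\phi_1$, such that $\phi_k\in\Hc_k$ for all $k\leq K$. Then there exist a normal form $\psi$ and a biholomorphism germ $G:X_\psi\to X_\phi$ such that $G={\rm Id}+O(|c|^j)$.
\end{thm}
\begin{proof}
Let $m=j+4$. The integer $K>m$ will be chosen in Step 2. Let $\phi^0=(a,b)$ be the polynomial normal form obtained from $\phi$ by discarding the terms of weight greater than $K$. Then $J_\phi-J_{\phi^0}$ vanishes to order at least $K$ along $C$.

We write $\xi=\xi_{\phi^0}$, and let $p_0:\Uc\to X_{\phi^0}$ be given by Proposition \ref{p:leaf}. We denote by $J$ the complex structure of $Z$, and fix a Riemannian metric on $Z$, independent of $\phi$. The constants implied by $\lesssim$ may depend on $\phi$ and $K$.

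\medskip
\emph{Step 1. A flow along the leaves.} Consider the real vector field
$$V=f\xi+\bar f\bar\xi,\qquad f=\frac{\overline{\la-\la_0}}{\varrho+|\la-\la_0|^2}\,,$$
which does not depend on the chart. Near $W_\infty$, the function $f$ is $\mu$ times a smooth function, and
\begin{equation}\label{e:xi_infty}
\xi=\pa_z+(\kappa-a\mu^2)\pa_\mu+(b-\mu^{-1}Sc)\cdot\pa_c\,.
\end{equation}
Hence $V$ is smooth on $Z$ and tangent to $W_\infty$.

Let $\Lambda=1+\max_{Z_0}|\nabla V|$. This number involves only the parts of $a$ and $b$ which are linear in $c$. It is therefore determined by $b_0$ and $\phi_1$, and \emph{does not depend on $K$}.

Choose $\delta\in(0,\frac12)$ such that $\{|\zeta|\leq\delta,\,|c|\leq\delta\}\subseteq\Uc$. Then choose $\ep_0\leq\delta$ such that, for $|c|\leq\ep_0$, the structure $J_\phi$ is defined and
$$|a|\leq\tfrac14,\qquad|b|\leq\tfrac s4|c|,\qquad|\nabla V|\leq\Lambda.$$

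At the centre of a standard chart we have $\la_0=0$, $\varrho=1$ and $\dif\!\varrho=0$, and the metric of $N_0$, in the coordinates $c$, is Euclidean to first order. Over this point, \eqref{e:lambda0} and \eqref{e:xi} give
\begin{align*}
V\log|\zeta|&=\frac{|\la|^{-2}\re(a\bar\la^2)-1-\kappa|\la|^2}{1+|\la|^2}\,,\\
V\log|c|&=\frac{\re\bigl(\bar\la\langle b,c\rangle\bigr)-|\la|^2\langle Sc,c\rangle}{(1+|\la|^2)\,|c|^2}\,.
\end{align*}
Consequently, for $|c|\leq\ep_0$, we have $\bigl|V\log|\zeta|\bigr|\leq2$ and
\begin{equation}\label{e:rates}
\begin{aligned}
&V\log|c|\leq-s/10,&&\text{if }|\zeta|\geq\tfrac12\,;\\
&V\log|\zeta|\leq-2/5\ \text{ and }\ V\log|c|\leq s|\zeta|/4,&&\text{if }|\zeta|\leq\tfrac12\,.
\end{aligned}
\end{equation}
Thus $|c|$ decreases along an orbit for as long as $|\zeta|\geq\frac12$. Once the orbit has entered $\{|\zeta|\leq\frac12\}$ it remains there, $|\zeta|$ tends to zero exponentially, and $|c|$ grows by a factor less than $e^s$. So, if $\ep=e^{-s}\ep_0$, the flow $\Fl_t$ of $V$ is defined on $Z_\ep=\{|c|<\ep\}$ for all $t\geq0$, with values in $\{|c|\leq\ep_0\}$.

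Let $Z^+$ be the set of points $q\in Z_\ep$ whose forward orbit meets $\{|\zeta|\leq\frac12\}$, and let $T(q)\geq0$ be the first time at which it does. By \eqref{e:rates}, $Z^+$ is open. It contains $\iota(C)$ and is disjoint from $W_\infty$. By the continuity of the flow, $T(q)\to\infty$ as $q$ tends to a point of $Z_\ep\setminus Z^+$.

There is a constant $t_1$ such that $|\zeta(\Fl_tq)|<\delta$ for all $q\in Z^+$ and $t\geq T(q)+t_1$. We define
$$p(q)=p_0(\Fl_tq),\qquad t\geq T(q)+t_1\,.$$
As $V$ is tangent to the leaves, this does not depend on $t$, and $p=p_0$ near $\iota(C)$. For the same reason, $\Fl_t$ acts on the local leaf spaces by the holonomy of the foliation, which is holomorphic. Hence $p:Z^+\to X_{\phi^0}$ is a holomorphic submersion, with $\ker\dif\!p$ generated by $\xi$. Also, $|p(q)|=\lim_{t\to\infty}|c(\Fl_tq)|$, so that
\begin{equation}\label{e:decay}
|p(q)|\leq e^s\,|c(q)|\,e^{-sT(q)/10},\qquad|\zeta(q)|\leq e^{2T(q)}.
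\end{equation}

\medskip
\emph{Step 2. A new complex structure.} Since $\xi z=1$, the map $Q=(p,z)$ is a local biholomorphism from $Z^+$ to $X_{\phi^0}\times\overline C$. Let $J'$ be the pull-back by $Q$ of the complex structure of $X_\phi\times\overline C$. Then
$$\Delta=J'-J=(\dif\!Q)^{-1}\circ\bigl((J_\phi-J_{\phi^0})\oplus0\bigr)\circ\dif\!Q.$$

Fix $q\in Z^+$ and $t=T(q)+t_1$, so that $p=p_0\circ\Fl_t$ near $q$. By Gronwall's inequality, the derivatives of order $i$ of $\Fl_t$ at $q$ are $\lesssim e^{i\Lambda t}$, and $|(\dif\Fl_t)^{-1}|\leq e^{\Lambda t}$.

As $\dif\Fl_t$ preserves the tangent spaces to the leaves, any $u\in T_qZ$ can be written as $u'+u''$, with $u''$ tangent to the leaf and $|u'|\lesssim e^{\Lambda t}|\!\dif\!p(u)|$. By \eqref{e:xi_infty}, we have $|u''|\lesssim(1+|\zeta(q)|)\,|\!\dif\!z(u'')|$. Together with \eqref{e:decay}, this gives $|(\dif\!Q)^{-1}|\lesssim e^{(\Lambda+2)t}$ at $q$.

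The derivatives of $(\dif\!Q)^{-1}$ are polynomials in $(\dif\!Q)^{-1}$ and in the derivatives of $Q$. Hence there exists $\Lambda'$, depending only on $m$ and $\Lambda$, such that, for all $i\leq m$,
$$|\nabla^i\Delta(q)|\lesssim e^{\Lambda'T(q)}\,|p(q)|^{K-m}\lesssim|c(q)|^{K-m}\,e^{(\Lambda'-(K-m)s/10)\,T(q)}.$$
We now choose $K$ such that $(K-m)s>10\Lambda'$. Then these derivatives tend to zero at the boundary of $Z^+$ in $Z_\ep$. Therefore $\Delta$, extended by zero, is of class $C^m$ on $Z_\ep$. Its $m$-jet vanishes on $Z_\ep\setminus Z^+$ (in particular, on $W_\infty$) and on $Z_0$.

So $J'=J+\Delta$ is an almost complex structure of class $C^m$ on $Z_\ep$. The following three identities hold on $Z^+$ by construction. They hold on its complement because, there, $J'$ and $J$ have the same $1$-jet.

\quad(a) The Nijenhuis tensor of $J'$ is zero.

\quad(b) The projection $z:Z_\ep\to\overline C$ is $J'$-holomorphic.

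\quad(c) Outside $W_\infty$, the real vector field $R=\xi+\bar\xi$ satisfies $\mathcal L_RJ'=0$.

By (a) and the Newlander--Nirenberg theorem in finite regularity \cite{NijWoo}, $J'$ is a complex structure whose holomorphic functions are of class $C^m$. They are smooth on $Z^+$, where $J'$ is smooth.

\medskip
\emph{Step 3. Straightening.} Let $Y$ be $Z_0$ or $W_\infty$. Then $Y$ is a complex submanifold for $J'$, with the same induced complex structure as for $J$. Moreover:

\smallskip
$(*)$ \emph{If $h$ is $J'$-holomorphic, then its Taylor polynomial of degree $m-1$ along $Y$, in the transversal variables $c$ or $\mu$, is $J$-holomorphic.}
\smallskip

\noindent
Indeed, $\bar\pa h=-\frac{\rm i}2\dif\!h\circ\Delta$, where $\bar\pa$ refers to $J$, and the $(m-1)$-jet of this form vanishes along $Y$.

Let $\Sigma$ be a fibre of $Z_0\to\overline C$. The normal bundle of $\Sigma$ depends only on the $1$-jet of the complex structure along $\Sigma$, so it is trivial for $J'$. By Kodaira's theorem \cite{Kod}, the deformations of $\Sigma$ then fibre a neighbourhood of it. By the rigidity of the sphere, this neighbourhood can be taken $J'$-biholomorphic to the product of $\C P^1$ with a ball. We may assume that each of its spheres meets $W_\infty$ once and transversally.

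On this neighbourhood, there is a unique $J'$-holomorphic map $c'$ which is equal to $c$ on $W_\infty$. The spheres are the fibres of $(z,c')$.

Let $\nu$ be a $J'$-meromorphic function, of degree one on each sphere, which vanishes on $W_\infty$. By $(*)$, we have $\nu=\alpha\mu+\beta\mu^2+O(|\mu|^3)$, with $\alpha\neq0$ and $\beta$ holomorphic in $(z,c)$. On dividing $\nu$ by $\alpha(z,c')$, we may assume $\alpha=1$. Then $\la'=\nu^{-1}+\beta(z,c')$ and $\mu'=1/\la'$ satisfy
\begin{equation}\label{e:mu}
\mu'=\mu+O(|\mu|^3).
\end{equation}
Note that $\la'$ is the only $J'$-meromorphic function with a simple pole along $W_\infty$, and no other poles, such that $\la'-\la$ tends to zero at $W_\infty$.

By their uniqueness, $\la'$ and $c'$ change according to \eqref{e:mirror}. Thus $\Theta=(z,\la',c')$ is a globally defined biholomorphism germ, along $Z_0$, from $(Z,J')$ to $(Z,J)$.

We claim that, for $\la$ finite,
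\begin{equation}\label{e:jet}
c'=c+O(|c|^{m-1}),\qquad\la'=\la+O(|c|^{m-1}).
\end{equation}
By $(*)$, the Taylor coefficients of $c'-c$ along $Z_0$, of degree at most $m-2$, are holomorphic in $\la\in\C P^1$. They vanish at infinity, so they are zero. The corresponding coefficients of $\la'-\la$ are entire in $\la$. By \eqref{e:mu}, those of $\mu'-\mu$ vanish to order three at $\mu=0$. Hence those of $\la'-\la$ tend to zero at infinity, and so they are zero as well.

\medskip
\emph{Step 4. The normal form.} By (c), the functions
$$a'=R\la'+\kappa\la'^2,\qquad b'=Rc'+\la'Sc'$$
are $J'$-holomorphic outside $W_\infty$. We show that they are bounded near $W_\infty$.

The functions $c'-c$ and $\mu'-\mu$ are of class $C^4$, and vanish along $W_\infty$ to orders at least one and three, respectively. By Taylor's formula, $c'-c$ and $\la'-\la=(\mu-\mu')/(\mu\mu')$ are $O(|\mu|)$. So are their first derivatives in the directions of $z$ and $c$, while their derivatives in the directions of $\mu$ are bounded. By \eqref{e:xi_infty}, the components of $R$ along $z$ and $\mu$ are bounded, and those along $c$ are $O(|\mu|^{-1})$. Hence $R(\la'-\la)$ and $R(c'-c)$ are bounded, and therefore so are
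\begin{align*}
a'&=a+R(\la'-\la)+\kappa(\la'-\la)(\la'+\la),\\
b'&=b+R(c'-c)+(\la'-\la)Sc'+\la S(c'-c).
\end{align*}

By Liouville's theorem, $a'$ and $b'$ are holomorphic functions of $(z,c')$ alone. As $Rz=1$, this means that $\Theta$ maps $R$ to $\xi_\psi+\bar\xi_\psi$, where $\psi=(a',b')$.

The form $\xi_\psi\dif\!z$ is globally defined, because $\xi\dif\!z$ and $\Theta$ are. Hence so are $a'\dif\!z^2$ and $b'\dif\!z$. Also, $R$ is tangent to $Z_0$, so \eqref{e:jet} and the last two formulae give $\psi=\phi^0+O(|c|^{m-1})$. Thus $\psi$ is a normal form.

Finally, $p:(Z^+,J')\to X_\phi$ is holomorphic and $Rp=0$. So $p\circ\Theta^{-1}$ is holomorphic near $\iota(C)$, and is annihilated by $\xi_\psi$. By Proposition \ref{p:leaf}(i), the map $G=p\circ\Theta^{-1}\circ\iota$ is holomorphic from $X_\psi$ to $X_\phi$. From \eqref{e:jet} and $p\circ\iota={\rm Id}$ we obtain $G={\rm Id}+O(|c|^{m-1})$. In particular, $G$ is a biholomorphism germ.
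\end{proof}

\section{The classification of the positive embedding germs}

Let $X$ be a marked embedding germ. A \emph{parametrisation} of $X$ is the germ along $C$ of a smooth map $F:N_0\to X$ which is the identity on $C$, is holomorphic on the fibres, and whose differential induces the marking.

We shall use only charts of $X$ in which $C$ is the first coordinate axis. In such a chart, the components of $F$ belong to $\Ac$, and the matrix $DF=(\pa_xF,\pa_cF)$ is invertible near $C$. Hence the equation $L_\phi F=0$ determines a unique $\phi$. This is a deformation datum, because $F|_C$ and the marking are holomorphic. Thus the parametrisations with datum $\phi$ are just the isomorphisms of marked germs $X_\phi\to X$. We call $F$ \emph{normal} if $\phi$ is a normal form.

Parametrisations exist. To see this, cover $C$ by finitely many charts $u_i$ of $X$, and let $(f_i)$ be a subordinate partition of unity on $C$. For $q\in C$, set
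$$l_q=\sum_if_i(q)\,(\dif\!u_i)_q^{-1}\bigl(u_i-u_i(q)\bigr).$$
This is a holomorphic chart of $X$ at $q$, with values in $T_qX$. It is tangent to the identity, maps $C$ into $T_qC$, and depends smoothly on $q$. The maps $l_q^{-1}$, composed with a smooth splitting $N\to TX|_C$, give a parametrisation.

Given two parametrisations $F$ and $F'$, write $F'-F=w(F)$ in a chart of $X$, where $w$ is a combination of $\pa_x$ and $\pa_c$ with coefficients in $\Ac$. We say that $F$ and $F'$ \emph{agree below weight $k$} if $w$ has weight at least $k$. Equivalently, the first component of $F'-F$ is $O(|c|^k)$ and the others are $O(|c|^{k+1})$. This always holds for $k=1$. The term of weight $k$ of $w$ is then the \emph{leading difference} $v\in\Gamma(\Gc_k)$.

These notions do not depend on the chart. Indeed, a change of chart preserves $C$, so the quadratic terms which it introduces are $O(|c|^{2k})$ in the first component and $O(|c|^{2k+1})$ in the others.

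Let $L=L_{(0,b_0c)}$, and for $v\in\Gamma(\Gc_k)$ define $Dv=[L,v]\dif\!\bar x$.

\begin{lem}\label{l:formal}
Let $F$ be a parametrisation with datum $\phi$, and let $k\geq1$.

\quad{\rm (i)} For any $v\in\Gamma(\Gc_k)$ there exists a parametrisation $F'$ which agrees with $F$ below weight $k$, with leading difference $v$.

\quad{\rm (ii)} The datum $\phi'$ of any such $F'$ satisfies $\phi'_i=\phi_i$ for $i<k$, and $\phi'_k=\phi_k-Dv$.

\quad{\rm (iii)} The sections $v$ for which $\phi_k-Dv\in\Hc_k$ form an affine space of dimension $\dim H^0(C,\Gc_k)$.
\end{lem}
\begin{proof}
For (i), define $F'$ on the fibre over $q$ by $l_q\circ F'=l_q\circ F+\dif\!l_q\bigl(v(F)\bigr)$.

For (ii), we have $F'=F+w(F)$ and $L_\phi F=L_{\phi'}F'=0$. Hence
$$(L_\phi-L_{\phi'})(F')=[L_\phi,w](F).$$
A derivation of weight at least $i$ raises by $i$ the order of vanishing along $C$. Therefore, on the left, replacing $F'$ by $F$ only alters terms of weight higher than the leading one. The field $[L_\phi,w]$ has weight at least $k$, and its term of weight $k$ is $[L,v]$. This proves (ii).

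For (iii), let $v=f\pa_x+h\cdot\pa_c$. By \eqref{e:lambda0} and $\pa_xb_0=0$, we have $Dv=\bar\pa v+n(v)\dif\!\bar x$, where $\bar\pa$ is the operator of $\Gc_k$ and
$$n(v)=\bigl((b_0c\cdot\pa_c)f\bigr)\pa_x+\bigl((b_0c\cdot\pa_c)h-b_0h+\varrho fSc\bigr)\cdot\pa_c\,.$$
The decomposition $N_0=\bigoplus N_i$ induces one of $\Gc_k$ into parallel subbundles. For a suitable ordering of these, the bundle map $n$ is strictly triangular. Indeed, $b_0$ is strictly triangular, and $f\mapsto\varrho fSc$ maps the first summand of $\Gc_k$ into the second and commutes with the diagonal automorphisms of $N_0$.

We can therefore solve for the components of $v$ successively, by Hodge theory. The orthogonal projection of $v$ on $H^0(C,\Gc_k)$ can be prescribed arbitrarily, and it determines $v$.
\end{proof}

A \emph{formal normal parametrisation} is a sequence of parametrisations $(F_k)_{k\geq0}$ such that, for any $k\geq1$, the map $F_k$ agrees with $F_{k-1}$ below weight $k$, and the datum of $F_k$ is harmonic in weights at most $k$. Two such sequences are identified if their $k$-th terms agree below weight $k+1$, for all $k$. Any normal parametrisation defines a formal one, by the constant sequence.

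\begin{thm}\label{thm:main}
Let $C$ be a compact Riemann surface and let $N$ be a positive vector bundle over $C$. The marked embedding germs of $C$, with normal bundle $N$, are, up to isomorphisms, precisely the germs $X_\psi$ with $\psi\in\Bc$. Moreover, for any such germ $X$, the following assertions hold:

\quad{\rm (i)} Any formal normal parametrisation of $X$ is defined by a unique normal parametrisation.

\quad{\rm (ii)} Two normal parametrisations of $X$ which agree below weight $k_0+1$ are equal.

\quad{\rm (iii)} The pairs $(\psi,F)$, with $\psi\in\Bc$ and $F:X_\psi\to X$ an isomorphism of marked germs, are parametrised by the finite dimensional vector space $\Pc$.
\end{thm}
\begin{proof}
By Lemma \ref{l:formal}, once $F_{k-1}$ is given, the possible $F_k$, taken up to agreement below weight $k+1$, form an affine space of dimension $\dim H^0(C,\Gc_k)$. For $k>k_0$ this space is a point. Hence formal normal parametrisations exist, they are parametrised by $\Pc$, and each is determined by its terms of weight at most $k_0$.

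Let $(F_k)$ be one of them. The data of the $F_k$, for $k\geq1$, have the same first term $\phi_1$. Let $K>k_0$ be given by Theorem \ref{thm:conv} for this $\phi_1$ and $j=k_0+2$, and let $\phi$ be the datum of $F_K$. We obtain $\psi\in\Bc$ and $G:X_\psi\to X_\phi$.

Then $F=F_K\circ G$ is an isomorphism of marked germs from $X_\psi$ onto $X$; that is, a normal parametrisation. It agrees with $F_K$ below weight $k_0+1$. By the first paragraph, the formal normal parametrisation defined by $F$ is $(F_k)$.

Finally, parametrisations are holomorphic on the fibres, so two of them which agree below every weight are equal. This proves (i), and (ii) and (iii) follow.
\end{proof}

Note that each $\psi_k$ is obtained from a finite jet of $X$ along $C$, by solving finitely many $\bar\pa$-equations on $C$. For $k>k_0$, the Riemann--Roch theorem gives, with $d=\deg N$,
\begin{equation}\label{e:dim}
\dim\Hc_k=\binom{k+r-1}{k}\Bigl(\frac{kd}{r}+3g-3\Bigr)+r\binom{k+r}{k+1}\Bigl(\frac{kd}{r}+g-1\Bigr).
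\end{equation}

Any two markings differ by an automorphism of $N$. Thus, to classify the unmarked germs, one only has to take into account, in addition, the finite dimensional group ${\rm Aut}(C,N)$ of automorphisms of $N$ which cover automorphisms of $C$.

\begin{cor}\label{cor:semistable}
Suppose that $g\geq1$ and that $N$ is semistable, of positive degree. Then $\psi\mapsto X_\psi$ is a bijection from the vector space $\Bc$ onto the set of isomorphism classes of marked embedding germs.

If, further, $N$ is polystable, then ${\rm Aut}(C,N)$ acts linearly on $\Bc$, and its orbits are the isomorphism classes of embedding germs with normal bundle $N$.
\end{cor}
\begin{proof}
The first assertion holds because $\Pc=0$.

For the second, any automorphism $\theta$ of $C$ is an isometry. A holomorphic isomorphism $N\to\theta^*N$ is a holomorphic section of a unitary flat bundle, so it is parallel. Hence ${\rm Aut}(C,N)$ preserves the connection of $N=N_0$. It therefore acts linearly on each $\Hc_k$, and its action on the total space of $N$ gives isomorphisms between the corresponding germs $X_\psi$. By the first assertion, this action accounts for all the changes of marking.
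\end{proof}

\begin{cor}\label{cor:retraction}
An embedding germ with positive normal bundle admits a holomorphic retraction onto $C$ if and only if it has a normal form with $a=0$.
\end{cor}
\begin{proof}
If $a=0$ then the projection of $N_0$ onto $C$ is holomorphic for $J_\psi$.

Conversely, given a retraction, choose the charts $u_i$ so that it is the first projection, and choose the splitting of $TX|_C$ tangent to its fibres. The resulting parametrisation maps fibres into fibres, so its datum has $a=0$. The second summand of $\Gc_k$ is preserved by $D$. Hence we can take each $v$ in this summand, and the construction in Lemma \ref{l:formal}(i) again maps fibres into fibres. We obtain a formal normal parametrisation with $a=0$, to which Theorem \ref{thm:main}(i) applies.
\end{proof}

\section{The germs of the quaternionic geometries}

In this section $C=\C P^1$, and $N$ is endowed with a conjugation $\tau$ covering the antipodal map. A \emph{real} marked germ is one endowed with a conjugation which induces $\tau$ on $N$. Such a conjugation has no fixed points near $C$.

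The splittings of the Harder--Narasimhan filtration of $N$ form an affine space on which $\tau$ acts, so one of them is invariant (compare \cite{Qui}). We can thus choose the metric of $N=N_0$ to be invariant. Then $\tau$ induces conjugations on $\Hc_k$, $\Bc$ and $\Pc$. We indicate their fixed points by a superscript.

\begin{cor}\label{cor:real}
The real marked germs are, up to isomorphisms, precisely the germs $(X_\psi,\tau)$ with $\psi\in\Bc^\tau$. The equivariant normal parametrisations of any such germ are parametrised by $\Pc^\tau$.
\end{cor}
\begin{proof}
If $\psi\in\Bc^\tau$ then $\tau$ is antiholomorphic for $J_\psi$.

Conversely, given a real germ, we can make the family $(l_q)$ and the splitting of $TX|_C$ equivariant, by averaging. We obtain an equivariant parametrisation. If $F$ is equivariant then the affine space of Lemma \ref{l:formal}(iii) is preserved by $\tau$. Its fixed points form a real affine space of dimension $\dim_\C H^0(C,\Gc_k)$. They are exactly the leading differences in this space of the equivariant $F'$.

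So the equivariant formal normal parametrisations are parametrised by $\Pc^\tau$. The corresponding normal parametrisations are equivariant, by the uniqueness in Theorem \ref{thm:main}(i).
\end{proof}

Recall that germs of quaternionic manifolds of dimension $4n$ (anti-self-dual manifolds, if $n=1$) correspond to real germs with $N=E\otimes\ol(1)$, where $E=\C^{2n}$ (see \cite{AHS}, \cite{Sal}, \cite[\S2]{Pan1}). A marking corresponds to a quaternionic frame at the base point. Denote $H=H^0(\C P^1,\ol(1))$, and let negative symmetric powers be zero.

\begin{cor}\label{cor:quat}
The germs of quaternionic manifolds of dimension $4n$ are precisely those whose twistor spaces are the $X_\psi$, where $\psi=\sum_{k\geq2}\psi_k$ is an arbitrary series, of at most geometric growth, with real terms
$$\psi_k\in\bigl(\odot^{k-4}H\otimes\odot^kE^*\bigr)\oplus\bigl(\odot^{k-2}H\otimes\odot^{k+1}E^*\otimes E\bigr),$$
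and with $\psi_2\in\odot^3E^*\otimes E$ trace-free.

The series of a given germ is determined by a quaternionic frame at the base point and by $4n$ further real parameters. Two germs are isomorphic if and only if they have a series in common.
\end{cor}
\begin{proof}
We have $\Gc_k=\bigl(\odot^kE^*\otimes\ol(2-k)\bigr)\oplus\bigl(\odot^{k+1}E^*\otimes E\otimes\ol(-k)\bigr)$. This gives the spaces $\Hc_k$, and also
$$H^0(C,\Gc_1)=H\otimes E^*,\qquad H^0(C,\Gc_2)=\odot^2E^*,\qquad k_0=2.$$

An element $v=f\pa_x$ of $H^0(C,\Gc_2)$ is parallel, and $S={\rm Id}$. Hence $Dv=\varrho f\,c\cdot\pa_c\dif\!\bar x$ is harmonic. As $v$ varies, $Dv$ ranges, injectively, over the pure trace part of $\Hc_2=\odot^3E^*\otimes E$. Thus there is exactly one choice in weight two for which $\psi_2$ is trace-free, and it is real for a real germ. The remaining parameters are the real points of $H\otimes E^*$, and Corollary \ref{cor:real} completes the proof.
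\end{proof}

\begin{rem}
1) For $n=1$ and $k\geq3$, the term $\psi_k$ has $3k^2-7$ real coefficients. This agrees with the six functions of three variables found by Kruglikov and Schneider \cite{KruSch}, by counting differential invariants. In this case, $W$ is the blow-up of a complex null cone at its vertex, and $\psi$ is analogous to Penrose's null cone data \cite{Pen}.

2) For $N=\ol(2)$, Corollary \ref{cor:real} classifies the germs of three-dimensional Einstein--Weyl spaces \cite{Hit}. For $N=l\ol(k)$, it classifies the embedding germs which appear in \cite[Corollary 4.3]{Pan1}. It also applies to the twistor space of any co-CR quaternionic manifold, near any twistor line, as the normal bundle of the latter is positive (see \cite{Pan1}).
\end{rem}

\begin{exm}
Let $n\geq1$, and let $w:E\to E$ be a homogeneous cubic map which is a real point of $\odot^3E^*\otimes E$. Then $(0,w)$ is a normal form. The corresponding twistor space is the space of leaves, near $\iota(C)$, of
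$$\pa_z-\la^2\pa_\la+\bigl(w(c)-\la c\bigr)\cdot\pa_c\,.$$
As $a=0$, it projects holomorphically and equivariantly onto $\C P^1$, so the quaternionic structure is induced by a hypercomplex one.
\end{exm}

We end with the case of curves of positive genus in surfaces, where the classification takes its simplest form.

\begin{exm}
Let $g\geq1$, let $N$ be a line bundle of any degree $d\geq1$, and let $\omega_C$ be the canonical bundle. Complex conjugation and the metrics identify $\Hc_k$ with the conjugate of
$$H^0\bigl(C,\omega_C^2\otimes N^k\bigr)\oplus H^0\bigl(C,\omega_C\otimes N^k\bigr),$$
which has dimension $2kd+4g-4$.

By Corollary \ref{cor:semistable}, the germs of surfaces containing $C$ with normal bundle $N$, up to isomorphisms which are the identity on $C$, correspond bijectively to the sequences of such pairs of differentials with at most geometric growth, modulo the action of $\C^*$ with weight $k$ on the $k$-th term.

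The zero sequence gives the total space of $N$. By Corollary \ref{cor:retraction}, the germs which retract onto $C$ are those for which all the quadratic differentials vanish.
\end{exm}

\end{document}
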